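\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Un}{\mathrm U}
\newcommand{\g}{\mathfrak g}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\be}{\mathbf e}
\newcommand{\st}{\mathsf t}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ReTr}{Re\,Tr}
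\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\title[Area law at every coupling on anisotropic lattices]{Area law at every coupling for anisotropic lattice Yang--Mills theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove area law for pure $\SU(N)$ and $\Un(N)$ lattice Yang--Mills theories at every value of the bare coupling, for all $N\ge2$ and $d\ge3$, provided that the lattice spacing in two directions is small enough relative to the others. This includes $\SU(3)$ in four dimensions. In three dimensions, it gives confinement for $\SU(N)$ in a regime where every plaquette is arbitrarily weakly coupled. The theorem is false for $N=1$. We show that non-commutativity makes it almost free to insert a piece of center vortex with smeared ends, and use this to bound Wilson loops by a plaquette percolation model. The isotropic problem remains open.
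\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Wilson \cite{Wil74} proposed that quarks are confined because the expectation of a large loop observable decays exponentially in the enclosed area. For the gauge group $\SU(N)$ in dimensions three and four, this \emph{area law} is conjectured at every coupling. Weak coupling is the case relevant to the continuum theory. It is also the case where the group has to matter, since four-dimensional $\Un(1)$ theory deconfines there \cite{Guth80,FS82}.

The known theorems are mainly of two kinds. Write the plaquette weight as $\exp(\beta\ReTr U_p)$. Theorems of the first kind assume strong coupling. Osterwalder and Seiler \cite{OS78} treated $\beta\le c_d/N$. Cao, Nissim and Sheffield reached $\beta\le c_d$ for $\Un(N)$ \cite{CNS25a}, and then $\beta<N/(8(d-1))$ for $\Un(N)$ and $\SU(N)$ \cite{CNS25b}. Theorems of the second kind hold at all $\beta$ in dimension three, but rest on an Abelian mechanism and need a central $\Un(1)$ subgroup \cite{GM82,Fro79,Cha26,Tom26}. They do not apply to $\SU(N)$. There are also criteria which deduce area law from strong forms of mass gap \cite{DF80,Cha21}. The introduction of \cite{CNS25a} singles out what is missing: an argument which works at large $\beta$ with $N$ fixed, makes essential use of $N>1$, and controls the string tension.

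In this paper, we give such an argument on anisotropic lattices. Write $\Z^d=\Z^2\times\Z^{d-2}$, and call the planes $\Z^2\times\{y\}$ \emph{sheets}. Directions $1,2$ are \emph{longitudinal}, and the others are \emph{transverse}. A plaquette is \emph{longitudinal}, \emph{mixed} or \emph{transverse} according as it has zero, one or two transverse directions. We give it the weight $\exp(\beta_p\ReTr U_p)$, where
\begin{equation}\label{eq:couplings}
\beta_p=\kappa\ \text{ (longitudinal)},\qquad \beta_p=\beta\ \text{ (mixed)},\qquad \beta_p=\varepsilon\ \text{ (transverse)}.
\end{equation}
The remaining notation in our main theorem is standard, and is recalled in Section \ref{sec:prelim}.

\begin{theorem}[Area law]\label{thm:main}
Let $d\ge3$, $N\ge2$, and $G\in\{\SU(N),\Un(N)\}$. There is a constant $C=C(d,N)$ with the following property. Let $\beta>0$ be arbitrary, set $\xi:=\exp(C(1+\beta^2))$, and suppose that $\kappa\ge\xi$ and $|\varepsilon|\le\xi^{-1}$. Then there is $\sigma=\sigma(d,N,\beta,\kappa)>0$ such that
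\[
|\langle W_\ell\rangle_\Lambda|\le\exp(-\sigma\area(\ell))
\]
for every finite box $\Lambda$ and every rectangular loop $\ell$ in $\Lambda$. For loops which do not lie in a sheet and have both side lengths at least $\xi$, one may take $\sigma=\xi^{-1}$. The same bounds hold in every infinite-volume Gibbs measure.
\end{theorem}

The couplings \eqref{eq:couplings} arise when the usual Yang--Mills action is discretized on a rectangular lattice. On $(a\Z)^2\times(b\Z)^2$, with bare coupling $g$ and aspect ratio $\gamma=b/a$, Wilson's prescription gives $\beta=2/g^2$, $\kappa=\gamma^2\beta$ and $\varepsilon=\gamma^{-2}\beta$. The hypotheses of Theorem \ref{thm:main} then read $\gamma^2\ge\xi\max(\beta,\beta^{-1})$, so we obtain the following.

\begin{cor}[Four dimensions]
For every $N\ge2$ and every bare coupling $g>0$, four-dimensional $\SU(N)$ Yang--Mills theory on $(a\Z)^2\times(b\Z)^2$ satisfies area law once $b/a$ is large enough. For $g\le1$, it suffices that $b/a\ge\exp(C_N/g^4)$.
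\end{cor}

\begin{remark}\label{rem:after}
Some comments on Theorem \ref{thm:main} are in order.
\begin{enumerate}
\item When $d=3$ there are no transverse plaquettes. Thus, starting from isotropic $\SU(N)$ theory at any $\beta$, we obtain area law by making one of the three couplings \emph{weaker still}. To our knowledge, area law for $\SU(N)$ on $\Z^3$ was not previously proven in any regime with all couplings weak.

\item The theorem fails for $N=1$. In a fixed box, let $\kappa\to\infty$ and $\varepsilon\to0$. The sheets become flat, and the transverse edges form independent planar XY models at inverse temperature $\beta$. The expectation of a loop with longitudinal side $R_1$ and transverse side $R_2$ tends to the $R_2$-th power of the XY two-point function at distance $R_1$. The bound with $\sigma=\xi^{-1}$ would make this function decay exponentially at every $\beta$, contrary to \cite{FS81}.

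\item The theorem does not follow from Fr\"ohlich's comparison \cite{Fro79} of $\SU(N)$ with its center. At large $\beta$ and $\kappa$, the $\Z_N$ theory already has perimeter law on a single three-dimensional slice containing a sheet.

\item We do not prove the isotropic conjecture. The anisotropy we need grows rapidly with $\beta$, and for $d=4$ one of the six plaquette orientations carries a small coupling. Our regime is not expected to have a rotation invariant continuum limit. We also do not prove a mass gap.
\end{enumerate}
\end{remark}

\begin{remark}[Future directions]
Asymptotic freedom suggests that $\xi=\exp(C(1+\beta))$ should suffice. For loops in a sheet, the string tension should be of order $1/\kappa$, and our lower bound is much smaller. To reach bounded anisotropy by the present route, one would need a substitute for Proposition \ref{prop:local} which does not rely on the sheets being nearly flat.
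\end{remark}

We now describe the proof. Given the sheets, the transverse edges between two neighboring sheets form a planar spin system in a background gauge field. The criterion of \cite{DF80} asks for exponential decay in every background. This cannot be expected at large $\beta$, because a curved background can break the continuous symmetry to a finite one. Perturbing around $\kappa=\infty$, $\varepsilon=0$ by a cluster expansion would require mixing estimates for all observables of the planar system. We avoid both requirements, and use only an estimate on ratios of partition functions at one scale $L$.

Multiply the plaquette variables along a segment of length $L$ by an element of the center of $\SU(N)$. The planar system then sees a point flux at each end of the segment. We smear each flux over a disc of radius comparable to $L$. Our first main step shows that the resulting \emph{dressed twist} changes the logarithm of the planar partition function by $O(\beta^2/\log L)$, whatever the boundary condition. Two properties of the group enter here. Since $\mathfrak{su}(N)$ is spanned by commutators, slowly varying backgrounds are almost invisible. Since $\SU(N)$ is simply connected, the change in the twist can be gauge transformed into a slowly varying one.

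In the second main step, we multiply the gauge field by a uniformly random center-valued field $h$ on a coarse lattice. This twists the action by $dh$. We introduce the twists one coarse plaquette at a time, resampling a few edges after each. Conditionally on the initial field and the randomness used in resampling, $h$ is a $\Z_N$ gauge field. Away from rare defects, its interactions are tiny except for those among longitudinal plaquettes. Area law for such a field follows from a percolation argument.

\begin{remark}[Relation to earlier work on anisotropic theories]
The description of Yang--Mills theory as an array of planar sigma models goes back to the transverse lattice of Bardeen and Pearson \cite{BP76}; see also \cite{DF80}. Orland \cite{Orl05,Orl06} argued that three-dimensional $\SU(N)$ theory confines at anisotropic weak coupling. He assumed a mass gap and clustering for the sigma model, and used perturbation theory in the Hamiltonian formulation. The case $d=3$ of Theorem \ref{thm:main} proves the Euclidean lattice form of this prediction. A very recent preprint of Shen \cite{Shen26} concerns the mass gap of anisotropic lattice Yang--Mills at ``semi-strong'' couplings. We do not use it.
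\end{remark}

\begin{remark}[Relation to Polyakov's conjecture]
Exponential decay at all temperatures for the planar $O(n)$ models, $n\ge3$, was recently proven in \cite{OAI26,DHY26}. The mechanism behind our Proposition \ref{prop:convex} is that of \cite{OAI26}: one represents a slow rotation as a commutator of fast ones on each of $\log L$ scales, and retains a nonnegative square. We need it for $\SU(N)$-valued spins, with curved backgrounds and arbitrary matrix couplings, so we give a complete proof in that setting. The passage to exponential decay in \cite{OAI26} uses sign clusters and correlation inequalities, which are not available here. Stability of the $O(n)$ results under anisotropy in spin space is studied in \cite{Pei26}, partly by means of coarse auxiliary variables and a residual sign symmetry.
\end{remark}

\begin{remark}[Relation to vortices and random surfaces]
The idea that cheap thick vortices cause confinement is due to 't Hooft \cite{tH78} and Mack and Petkova \cite{MP80}. The link between Wilson loops and spanning surfaces of random plaquettes appears in \cite{ACCFR83,DS25}. We generate our plaquettes by the method of Edwards and Sokal \cite{ES88}.
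\end{remark}

The paper is organized as follows. Section \ref{sec:prelim} fixes notation and parameters, and proves two elementary estimates. Section \ref{sec:planar} proves the estimate for the planar model. Section \ref{sec:full} applies it to the full model and proves Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Fix $d\ge3$, $N\ge2$ and $G\in\{\SU(N),\Un(N)\}$. Let $\g:=\mathfrak{su}(N)$. Let $\cZ$ be the center of $\SU(N)$, identified with the $N$-th roots of unity. For matrices, $|\cdot|$ is the operator norm and $\tr=\frac1N\Tr$. The unit vectors of $\Z^d$ are $\be_1,\dots,\be_d$. Lattice distances are measured in $\ell^\infty$, and sites at distance one are called \emph{$*$-adjacent}. The \emph{base} of a plaquette is its lowest corner. Unless stated otherwise, constants $C,c>0$ and implied constants depend only on $d$ and $N$.

\begin{definition}[Configurations and loops]
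A configuration, or \emph{connection}, assigns a group element $U_e$ to each oriented edge, with $U_{e^{-1}}=U_e^{-1}$. The \emph{holonomy} along a path is the ordered product of the $U_e$. For a plaquette $p$ with directions $i<j$, we write $U_p$ for the holonomy around $p$ which starts at the base in direction $i$. For a loop $\ell$ with holonomy $U_\ell$, let $W_\ell(U):=\tr U_\ell$. A rectangular loop with side lengths $R_1,R_2$ has $\area(\ell)=R_1R_2$. The gauge transform of $U$ by a group-valued function $u$ on sites is $U^u_e:=u_x^{-1}U_eu_{x'}$, where $e=(x,x')$.
\end{definition}

\begin{definition}[Lattice Yang--Mills]
Given couplings $(\beta_p)$ and a box $\Lambda$, let $\langle\cdot\rangle_\Lambda$ be expectation under the probability measure proportional to
\[
\exp\Big(\sum_{p\subseteq\Lambda}\beta_p\ReTr U_p\Big)\,dU,
\]
where $dU$ is product Haar measure on $G$ over the edges of $\Lambda$. Given a finite edge set $\cE$ and a configuration outside $\cE$, called the boundary condition, define $\langle\cdot\rangle_\cE$ in the same way, integrating over the edges of $\cE$ and summing over the plaquettes with an edge in $\cE$. A Gibbs measure on $\Z^d$ is a measure with these conditional laws.
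\end{definition}

\subsection{Parameters}

It is convenient to allow inhomogeneous couplings. Except in the proof of Theorem \ref{thm:main}, we fix $\beta\ge1$, an integer $L\ge2$, and $\kappa$ such that
\begin{equation}\label{eq:par1}
\delta:=\frac{\beta^2}{\log L}\le\delta_0,\qquad \kappa\ge L^{20},
\end{equation}
where $\delta_0=\delta_0(d,N)>0$ is sufficiently small. We assume that
\begin{equation}\label{eq:par2}
\beta_p=\kappa\ \text{ (longitudinal)},\qquad |\beta_p|\le\beta\ \text{ (mixed)},\qquad |\beta_p|\le L^{-3}\ \text{ (transverse)}.
\end{equation}
In particular $L\ge e^{1/\delta_0}$ is as large as we like. We often use that $\beta L^{-1/4}=O(\delta)$.

\subsection{Two elementary estimates}

The first estimate is the familiar perimeter bound (compare \cite[Lemma 12.3]{Cha21}). It will handle thin loops.

\begin{lemma}\label{lem:perimeter}
There is $c_\kappa>0$, depending on $d,N,\kappa$, such that $|\langle W_\ell\rangle_\cE|\le e^{-c_\kappa R}$ whenever $\ell\subseteq\cE$ is a rectangular loop with a side of length $R$.
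\end{lemma}

\begin{proof}
No two edges of that side share a plaquette, so they are independent given all other edges. Each has conditional density at least $\theta:=e^{-4dN\kappa}$ with respect to Haar measure. A Haar matrix has mean zero, so each conditional mean has norm at most $1-\theta$. The conditional mean of $W_\ell$ is therefore at most $(1-\theta)^R$ in absolute value.
\end{proof}

The second estimate says that the sheets are nearly flat outside a sparse set. Let $M:=L^5$. A \emph{tile} is the set of longitudinal plaquettes based in $(Mv+[0,M)^2)\times\{y\}$, for some $v\in\Z^2$ and $y\in\Z^{d-2}$. A tile is \emph{rough} if it contains a plaquette with $\dist(U_p,\cZ)>L^{-4}$. Multiplying edge variables by elements of $\cZ$ does not affect roughness.

\begin{lemma}\label{lem:rough}
Given all edges other than its interior edges, a tile is rough with probability at most $\exp(-L^{11})$.
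\end{lemma}

\begin{proof}
Let $\mathcal H$ be the sum of $\|U_p-I\|_{\mathrm{HS}}^2$ over the tile. The conditional density is proportional to $\exp(-\kappa\mathcal H/2+O(\beta M^2))$. On a rough tile, $\mathcal H>L^{-8}$.

Write the holonomy around the tile as $e^X$, with $X$ in the Lie algebra of $G$ and $|X|\le C$. Put $I$ on the horizontal edges, and $e^{nX/M^2}$ on the vertical edges of column $n$, for $0\le n\le M$. This configuration has boundary holonomy $e^X$, so some gauge transform of it has the prescribed boundary values. All its plaquette variables are conjugate to $e^{X/M^2}$. The configurations within $M^{-2}$ of it on each interior edge have $\mathcal H\le CM^{-2}$, and form a set of Haar measure at least $\exp(-CM^2\log M)$. Hence the probability in question is at most
\[
\exp\big(-\tfrac12\kappa L^{-8}+C\kappa L^{-10}+CL^{10}(\beta+\log L)\big)\le\exp(-L^{11}).\qedhere
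\]
\end{proof}

\section{Planar model}\label{sec:planar}

In this section, we show that a planar $\SU(N)$ spin system is insensitive to dressed twists.

For $x\in\Z^2$, let $\bar x:=(x+(\frac12,\frac12))/L$ be its rescaled position. For an edge $e=(x,x')$, let $\bar e$ be the segment from $\bar x$ to $\bar x'$. In rescaled coordinates, each integer point $o\in\Z^2$ is the center of a plaquette, which we denote by $p_o$. Define the rectangles
\[
\cR_t:=[-t,1+t]\times[-t,t].
\]
Thus $\cR_0$ is the segment from $o_0:=(0,0)$ to $o_1:=(1,0)$. Let $V:=\{x:\bar x\in\cR_{1/2}\}$, and let $E$ be the set of positively oriented edges with an endpoint in $V$.

\begin{definition}[Planar model]
Fix complex $N\times N$ matrices $(S_e)_{e\in E}$ with $|S_e|\le\beta$, and boundary spins $g_x\in\SU(N)$ for $x\notin V$. For an $\SU(N)$-valued connection $A$, let
\[
Z(A):=\int\exp\Big(\sum_{e=(x,x')\in E}\ReTr(g_x^{-1}A_eg_{x'}S_e)\Big)\prod_{x\in V}dg_x,
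\]
where $dg_x$ is Haar measure on $\SU(N)$. We write $\E$ for the associated expectation.
\end{definition}

All estimates will be uniform in $(S_e)$ and the boundary spins. By Haar invariance, $Z(A)$ with boundary spins $g$ equals $Z(A^u)$ with boundary spins $u^{-1}g$. The choice of orientations is immaterial, since reversing $e$ amounts to replacing $S_e$ by $S_e^*$.

Fix a smooth function $\varphi$ on $\R^2$ which equals $1$ near the origin and is supported in the disc of radius $1/20$. For $o\in\Z^2$, let
\begin{equation}\label{eq:alpha}
\alpha_o(e):=\frac1{2\pi}\int_{\bar e}\varphi(\cdot-o)\,d\arg(\cdot-o).
\end{equation}
Note that $\sum_e|\alpha_o(e)|=O(L)$, and that for each $e$ there is at most one $o$ with $\alpha_o(e)\ne0$.

\begin{definition}[Dressed twist]
A \emph{dressed twist} is a connection on the edges inside $\cR_{3/4}$ of the form
\[
B_e=z_e\exp\big(-\alpha_{o_0}(e)T_0-\alpha_{o_1}(e)T_1\big).
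\]
Here $T_i\in\g$, $|T_i|\le2\pi$, and $z$ is a $\cZ$-valued connection whose counterclockwise holonomy is $e^{T_i}$ around $p_{o_i}$, and $1$ around every other plaquette.
\end{definition}

The exponential factor cancels the point flux of $z$ at $o_i$ and spreads it over a disc. We can now state the main result of the section.

\begin{theorem}[Insensitivity to dressed twists]\label{thm:planar}
Let $B,\hat B$ be dressed twists whose central parts $z,\hat z$ agree on all edges which do not cross $\cR_0$. Then
\[
|\log Z(\hat B)-\log Z(B)|\le C\delta.
\]
\end{theorem}

In Sections \ref{sec:ward} and \ref{sec:convex}, we fix a connection $A$ with $A_e=I+O(1/L)$. Constants there may also depend on the implied constants in the hypotheses. In our application these depend only on $N$.

\subsection{Ward identities}\label{sec:ward}

\begin{notation}
An \emph{edge field} $b$ assigns a complex $N\times N$ matrix to each $e\in E$. Products of edge fields are taken edge by edge. When a function $f$ on sites appears in such a product, it is evaluated at the initial point of the edge. We write $\|b\|_1=\sum_e|b_e|$ and $(df)_e=f_{x'}-f_x$, and $\nabla b$ stands for the differences $b_{e+\be_\nu}-b_e$. An edge field is \emph{supported in $\cR_t$} if it vanishes on $(x,x')$ whenever $\bar x\notin\cR_t$.
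\end{notation}

For $e=(x,x')$, let $M_e:=A_eg_{x'}S_eg_x^{-1}$, and define the \emph{current}
\[
J(b):=\sum_{e\in E}\ReTr(b_eM_e).
\]
The Gibbs weight is $e^{J(I)}$, and we have the deterministic bound
\begin{equation}\label{eq:trivial}
|J(b)|\le N\beta\|b\|_1.
\end{equation}

Let $f:\Z^2\to\g$ vanish outside $V$. Let $X_f$ be the derivative at $t=0$ along $g_x\mapsto e^{tf_x}g_x$. Put $\tilde f_e:=A_ef_{x'}A_e^{-1}$ and $Df:=\tilde f-f$. Then $X_fM_e=\tilde f_eM_e-M_ef_x$, so that
\begin{equation}\label{eq:tau}
X_fJ(b)=J(\tau_fb),\qquad \tau_fb:=b\tilde f-fb=b\,Df+[b,f].
\end{equation}
In particular, $\tau_fI=Df$ and $\tau_f^2I=(Df)^2+[Df,f]$. Integrating by parts once and then twice, we obtain for every smooth function $F$ of the spins that
\begin{equation}\label{eq:ward}
\E[X_fF]=-\E[J(Df)F],\qquad \E[X_f^2F]=\E\big[\big(J(Df)^2+J(\tau_f^2I)\big)F\big].
\end{equation}
Taking $F=1$ gives
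\begin{equation}\label{eq:ward0}
\E J(Df)^2+\E J\big((Df)^2\big)+\E J([Df,f])=0.
\end{equation}
Here and below, $\E J(b)^2$ means $\E[J(b)^2]$. If $f=uH$, with $u$ real and bounded and $H\in\g$ fixed, then $Df=du\,H+O(1/L)$. Since $H$ commutes with itself,
\begin{equation}\label{eq:abelian}
|\tau_f^2I|\le C(du)^2+C/L.
\end{equation}

We first prove an estimate of Mermin--Wagner type.

\begin{lemma}\label{lem:mw}
If $b$ is supported in $\cR_{2/5}$, then $|\E J(b)|\le C\delta\|b\|_1+C\beta\sum_e|\Tr b_e|$.
\end{lemma}

\begin{proof}
It suffices to show that the traceless part of $\E M_e$ is $O(\delta)$ for each $e=(x,x')$ with $\bar x\in\cR_{2/5}$. Let $u$ be the logarithmic cutoff which equals $1$ at $x,x'$ and vanishes beyond distance $L^{1/4}$. Then $\sum(du)^2\le C/\log L$. Let $f=uH$. By \eqref{eq:trivial} and \eqref{eq:abelian}, $|J(\tau_f^2I)|\le C\beta/\log L$. By \eqref{eq:ward0}, $\E J(Df)^2$ obeys the same bound. As $|M_e|\le\beta$, \eqref{eq:ward} gives $\E[X_f^2M_e]=O(\delta)$. On the other hand,
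\[
X_f^2M_e=[H,[H,M_e]]+O(\beta/L).
\]
Now sum over a Hilbert--Schmidt orthonormal basis of $\g$, using the Casimir identity $\sum_H[H,[H,M_e]]=-2N(M_e-\tr(M_e)I)$.
\end{proof}

Next, we introduce the families of rotations through which non-commutativity enters. Given finitely many functions $f_i$ as above and real coefficients $\gamma_i$, set
\begin{equation}\label{eq:family}
\cL:=\sum_i\gamma_iX_{f_i}^2,\quad \cT:=\sum_i\gamma_i\tau_{f_i}^2,\quad Q:=\sum_i\gamma_iJ(Df_i)^2,\quad Y:=Q+J(\cT I).
\end{equation}
By \eqref{eq:tau} and \eqref{eq:ward},
\begin{equation}\label{eq:adjoint}
\cL J(b)=J(\cT b),\qquad \E[YF]=\E[\cL F].
\end{equation}

\begin{definition}[Helix]
The \emph{helix} with real amplitude function $\rho$, direction $\mu\in\{1,2\}$, frequency $\lambda>0$ and axes $H,H'\in\g$ is the family of four functions
\begin{equation}\label{eq:helix}
f^{\pm,\vartheta}(x):=\rho(x)\big(\cos(\lambda x_\mu+\vartheta)H\pm\sin(\lambda x_\mu+\vartheta)H'\big),\qquad\vartheta\in\{0,\pi/2\},
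\end{equation}
where $f^{\pm,\vartheta}$ has coefficient $\mp\frac14$.
\end{definition}

Put $\phi=\lambda(x'-x)_\mu$. By the addition formulas, $\sum_\vartheta f^{\pm,\vartheta}(x)\otimes f^{\pm,\vartheta}(x')$ equals
\begin{equation}\label{eq:tensor}
\rho(x)\rho(x')\big(\cos\phi\,(H\otimes H+H'\otimes H')\pm\sin\phi\,(H\otimes H'-H'\otimes H)\big).
\end{equation}
We have $\tau_f^2b=b\tilde f^2-2fb\tilde f+f^2b$. In the signed sum over a helix, the first and last terms cancel, by \eqref{eq:tensor} with $x=x'$. Therefore, for a helix,
\begin{equation}\label{eq:helixT}
(\cT b)_e=\rho(x)\rho(x')\sin\lambda\,\big(Hb_eH'-H'b_eH+O(|b_e|/L)\big)
\end{equation}
if $e=(x,x')$ has direction $\mu$, and $(\cT b)_e=0$ otherwise.

Since $[\g,\g]=\g$, we may fix $H_k,H_k'\in\g$ such that the commutators $[H_k,H_k']$ form a basis of $\g$. The next lemma improves \eqref{eq:trivial} by a factor $r$.

\begin{lemma}\label{lem:apriori}
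Let $1\le r\le\sqrt L$. Let $b$ be a $\g$-valued edge field which is supported in $\cR_{2/5}$ and vanishes outside a lattice square of side $O(r)$. If $b=O(r^{-1})$ and $\nabla b=O(r^{-2})$, then $\E J(b)^2\le C\beta^2$.
\end{lemma}

\begin{proof}
First let $f:\Z^2\to\g$ vanish outside a square in $V$ of side $O(r)$, with $f=O(1)$ and $df=O(1/r)$. We claim that
\begin{equation}\label{eq:fourth}
\E J(Df)^4\le C\beta^2.
\end{equation}
By linearity, we may assume $f=uH$. Then $|J(\tau_f^2I)|\le C\beta$, by \eqref{eq:abelian} and $r^2\le L$. Hence $\E J(Df)^2\le C\beta$. Applying \eqref{eq:ward} with $F=J(Df)^3$ gives $\E J(Df)^4=-3\E[J(Df)^2J(\tau_f^2I)]\le C\beta^2$, as claimed.

Again by linearity, we may assume that $b_e=r^{-1}\psi(x)[H,H']$ on edges $(x,x+\be_\mu)$, and that $b=0$ in the other direction. Here $\psi$ is real, $\psi=O(1)$ and $d\psi=O(1/r)$. Let $\chi$ be a cutoff at scale $r$ which equals $1$ on the support of $\psi$. Since $4\psi=(\psi+\chi)^2-(\psi-\chi)^2$, we may further assume that $\psi=\rho^2$, with $\rho=O(1)$ and $d\rho=O(1/r)$.

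Take the helix with amplitude $\rho$, direction $\mu$, frequency $1/r$ and axes $H,H'$. By \eqref{eq:helixT}, both $\cT I-b$ and $\cT b$ are $O(r^{-2})$, and they are supported on $O(r^2)$ edges. Thus $Y-J(b)=Q+O(\beta)$, which has $L^2$ norm $O(\beta)$ by \eqref{eq:fourth}. Also, $\E[YJ(b)]=\E J(\cT b)=O(\beta)$. It follows that
\[
\E J(b)^2=\E[YJ(b)]-\E[(Y-J(b))J(b)]\le C\beta+C\beta\big(\E J(b)^2\big)^{1/2},
\]
which implies the lemma.
\end{proof}

\subsection{Approximate convexity}\label{sec:convex}

The left side of the next inequality is the second derivative of $Z(e^{ta}A)/Z(A)$ at $t=0$. The trivial lower bound for it is $-C\beta$.

\begin{prop}\label{prop:convex}
Let $a$ be a $\g$-valued edge field supported in $\cR_{3/10}$, with $a=O(L^{-1})$ and $\nabla a=O(L^{-2})$. Then
\[
\E J(a)^2+\E J(a^2)\ge-C\delta.
\]
\end{prop}

\begin{proof}
Write $a_{(x,x+\be_\mu)}=\sum_k\psi_{\mu k}(x)[H_k,H_k']$. Fix a smooth, compactly supported function $\rho$ on $\R^2$ with $\sum_{v\in\Z^2}\rho(\cdot-v)^2=1$. Let $\mathcal D$ be the set of powers of two in $[L^{1/4},L^{1/2}]$, so that $|\mathcal D|\ge c\log L$.

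Let $r\in\mathcal D$. For each $v,\mu,k$ with $\psi_{\mu k}(rv)\ne0$, take the helix with amplitude $\rho(\cdot/r-v)$, direction $\mu$, frequency $1/r$ and axes $H_k,H_k'$, and multiply its coefficients by $r\psi_{\mu k}(rv)$. Let $(\gamma_i,f_i)_{i\in I_r}$ be the union of these families. Define $\cL_r,\cT_r,Q_r,Y_r$ by \eqref{eq:family}. The $f_i$ are supported in squares of side $O(r)$ with bounded overlap, and
\begin{equation}\label{eq:sizes}
|I_r|=O(L^2/r^2),\quad \gamma_i=O(r/L),\quad f_i=O(1),\quad df_i=O(r^{-1}),\quad \nabla df_i=O(r^{-2}).
\end{equation}
All edge fields below are supported in $\cR_{2/5}$. For $e=(x,x')$ in direction $\mu$, we have
\[
\sum_vr\psi_{\mu k}(rv)\rho(x/r-v)\rho(x'/r-v)\sin(1/r)=\psi_{\mu k}(x)+O\Big(\frac r{L^2}+\frac1{rL}\Big).
\]
Hence \eqref{eq:helixT} gives
\[
(\cT_rb)_e=\sum_k\psi_{\mu k}(x)(H_kb_eH_k'-H_k'b_eH_k)+O(L^{-5/4}|b_e|).
\]
In particular, on every edge,
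\begin{equation}\label{eq:Tr}
|\cT_rb|\le C|b|/L,\qquad \cT_rI=a+O(L^{-5/4}),\qquad \Tr(\cT_rb+ab)=O(L^{-5/4}|b|).
\end{equation}
If $b=O(1/L)$, then \eqref{eq:adjoint} and Lemma \ref{lem:mw}, applied to $\cT_rb+ab$, yield
\begin{equation}\label{eq:YJ}
\E[Y_rJ(b)]=\E J(\cT_rb)=-\E J(ab)+O(\delta).
\end{equation}

We claim that for $r\le s$ in $\mathcal D$,
\begin{equation}\label{eq:YQ}
\E[Y_rQ_s]=O(\delta+\beta^2r/s).
\end{equation}
By \eqref{eq:adjoint} and the product rule, the left side is
\begin{equation}\label{eq:twosums}
2\sum_{i\in I_r}\sum_{j\in I_s}\gamma_i\gamma_j\,\E J(\tau_{f_i}Df_j)^2+2\sum_{j\in I_s}\gamma_j\,\E\big[J(Df_j)J(\cT_rDf_j)\big].
\end{equation}

\emph{The first sum.} The field $\tau_{f_i}Df_j$ vanishes outside a square of side $O(r)$. Since $rs\le L$, \eqref{eq:tau} shows that it equals $[df_j,f_i]+O(1/(rs))$. By \eqref{eq:sizes}, Lemma \ref{lem:apriori} applies to $(s/r)[df_j,f_i]$. Using \eqref{eq:trivial} for the error, we get $\E J(\tau_{f_i}Df_j)^2\le C\beta^2r^2/s^2$. Each $i$ gives a nonzero term for only $O(1)$ values of $j$. The first sum is thus at most
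\[
C\cdot\frac{L^2}{r^2}\cdot\frac{rs}{L^2}\cdot\frac{\beta^2r^2}{s^2}=C\beta^2\frac rs
\]
in absolute value.

\emph{The second sum.} Let $m_j:=\cT_rDf_j$. This field is $O(1/(sL))$ and is supported on $O(s^2)$ edges. By \eqref{eq:tau} and \eqref{eq:ward},
\[
\E[J(Df_j)J(m_j)]=-\E J(m_jDf_j)-\E J([m_j,f_j])=O(\beta/L)+O(\delta s/L).
\]
Here we used \eqref{eq:trivial} for the first term, and Lemma \ref{lem:mw} for the second, which is traceless. Since $\sum_j|\gamma_j|=O(L/s)$, the second sum in \eqref{eq:twosums} is $O(\beta/s+\delta)=O(\delta)$. This proves \eqref{eq:YQ}.

Recall that $Y_s=Q_s+J(\cT_sI)$. Combining \eqref{eq:Tr}, \eqref{eq:YJ} and \eqref{eq:YQ}, we find for $r\le s$ that
\[
\E[Y_rJ(a)]=-\E J(a^2)+O(\delta),\qquad \E[Y_rY_s]=-\E J(a^2)+O(\delta+\beta^2r/s).
\]
Let $\bar Y$ be the average of $Y_r$ over $r\in\mathcal D$. Since $\sum_{r\le s}r/s\le2|\mathcal D|$, we conclude that
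\[
0\le\E(J(a)-\bar Y)^2=\E J(a)^2+2\E J(a^2)-\E J(a^2)+O(\delta+\beta^2/|\mathcal D|).
\]
The error term is $O(\delta)$, so the proposition follows.
\end{proof}

We now combine convexity with gauge invariance to show that the first derivative of $\log Z$ is small.

\begin{definition}[Profile]
Let $\mathsf b=(\mathsf b_1,\mathsf b_2)$ be a $\g$-valued one-form on $\cR_{3/4}$ with $C^2$ norm $O(1)$. An edge field $b$ \emph{has profile} $\mathsf b$ if $b_{(x,x+\be_\mu)}=L^{-1}\mathsf b_\mu(\bar x)+O(L^{-2})$.
\end{definition}

\begin{prop}\label{prop:current}
Suppose that $A-I$ has a profile $\mathsf A$. Let $a$ be a $\g$-valued edge field with profile $\mathsf a$, where $a$ and $\mathsf a$ are supported in $\cR_{1/5}$. Then $|\E J(a)|\le C\delta$.
\end{prop}

\begin{proof}
Let $\mathsf f$ be a $\g$-valued function supported in $\cR_{1/4}$ with $C^2$ norm $O(1)$, and put $f_x=\mathsf f(\bar x)$. Then
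\begin{equation}\label{eq:Df}
(Df)_{(x,x+\be_\nu)}=L^{-1}\big(\partial_\nu\mathsf f+[\mathsf A_\nu,\mathsf f]\big)(\bar x)+O(L^{-2}).
\end{equation}
So Proposition \ref{prop:convex} applies to $Df$. Together with \eqref{eq:ward0}, it gives
\begin{equation}\label{eq:onesided}
\E J([Df,f])\le C\delta.
\end{equation}
We will write $a$, up to a small error, as a sum of fields $[Df,f]$ with no minus signs. Define real functions $\psi_{\nu k}$ by
\[
\sum_k\psi_{\nu k}[H_k,H_k']=\tfrac14\mathsf a_\nu-\sum_k\big([[\mathsf A_\nu,H_k],H_k]+[[\mathsf A_\nu,H_k'],H_k']\big).
\]
Let $\lambda:=1+2\max_{\nu,k}\sup|\psi_{\nu k}|$. Let $\chi$ be a smooth cutoff which equals $1$ on $\cR_{1/5}$ and is supported in $\cR_{1/4}$. For each $\mu,k$, define $\mathsf f^{\pm,\vartheta}$ by \eqref{eq:helix} in the rescaled variable, with direction $\mu$, frequency $\lambda$, axes $H_k,H_k'$, and the sign-dependent amplitude
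\[
\rho_\pm:=\chi\sqrt{1\mp\psi_{\mu k}/\lambda}.
\]
These functions have $C^2$ norm $O(1)$. By \eqref{eq:tensor} and its derivative in $x'$ at $x'=x$, the sum $\sum_\vartheta[\partial_\nu\mathsf f^{\pm,\vartheta}+[\mathsf A_\nu,\mathsf f^{\pm,\vartheta}],\mathsf f^{\pm,\vartheta}]$ equals
\[
\rho_\pm^2\big(\mp2\lambda\mathbf 1_{\mu=\nu}[H_k,H_k']+[[\mathsf A_\nu,H_k],H_k]+[[\mathsf A_\nu,H_k'],H_k']\big).
\]
Summing over the sign, $\mu$ and $k$ gives $\chi^2\mathsf a_\nu=\mathsf a_\nu$. By \eqref{eq:Df}, the field $a-\sum[Df,f]$, where the sum runs over these $O(1)$ functions, is therefore $O(L^{-2})$. It is also traceless, so its current has expectation $O(\delta)$ by Lemma \ref{lem:mw}. Now \eqref{eq:onesided} gives $\E J(a)\le C\delta$. The same argument applies to $-a$.
\end{proof}

\subsection{Unwinding a dressed twist}

It remains to join two dressed twists by a path of slowly varying connections. The topological input is the following.

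\begin{lemma}\label{lem:extend}
Let $\Omega$ be the closure of $\cR_{3/4}\setminus\cR_{1/20}$. For each $K$ there is $K'$ such that every smooth $v:\Omega\to\SU(N)$ with $\|v\|_{C^3}\le K$ agrees outside $\cR_{1/10}$ with a map $\tilde v:\cR_{3/4}\to\SU(N)$ satisfying $\|\tilde v\|_{C^3}\le K'$.
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli, there are finitely many such maps $v_i$ with the property that, for each $v$, some $v_i^{-1}v$ takes values in a fixed small neighborhood of $I$. Since $\SU(N)$ is simply connected, each $v_i$ agrees outside $\cR_{1/15}$ with a smooth map $\tilde v_i$ on $\cR_{3/4}$. Take $\tilde v=\tilde v_i\exp(\chi\log(v_i^{-1}v))$, where $\chi$ is smooth, vanishes on $\cR_{1/15}$, and equals $1$ outside $\cR_{1/10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Let $\theta_0:=\frac1{2\pi}\arg(\cdot-o_0)$ and $\theta_1:=\frac1{2\pi}\arg(o_1-\cdot)$, using the principal branch. Their cuts are the horizontal half-lines to the left of $o_0$ and to the right of $o_1$. No rescaled site lies on the horizontal axis. Fix a smooth $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac13,\infty)$. For $t\in\R^2$, put
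\[
\Theta_0(t):=\chi(t_1)\theta_0(t),\qquad \Theta_1(t):=\chi(1-t_1)\theta_1(t).
\]
These functions have disjoint supports. We write $d\theta_i$ and $d\Theta_i$ for their differentials, continued smoothly across the cuts. Define
\[
u:=\exp(\Theta_0T_0+\Theta_1T_1),\qquad \mathsf A:=\sum_{i=0,1}\big(d\Theta_i-\varphi(\cdot-o_i)\,d\theta_i\big)T_i.
\]
The form $\mathsf A$ vanishes near $o_0$ and $o_1$, so it is smooth with $C^2$ norm $O(1)$. Outside $\cR_{1/20}$ it equals $u^{-1}du$. We regard functions such as $u$ as gauge transformations by evaluating them at $\bar x$.

For $e=(x,x')$, the integer $n_i(e):=\int_{\bar e}d\Theta_i-\Theta_i(\bar x')+\Theta_i(\bar x)$ is the signed number of crossings of the $i$-th cut. Its counterclockwise sum is $1$ around $p_{o_i}$, and $0$ around other plaquettes. Hence $z$ has the same plaquette holonomies as $\exp(n_0T_0+n_1T_1)$, and the two differ by a $\cZ$-valued gauge transformation. Applying this transformation to $B$, $\hat B$ and the boundary spins, we may assume that $z=\exp(n_0T_0+n_1T_1)$. Then
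\[
B^u_e=\exp\int_{\bar e}\mathsf A,
\]
so $B^u-I$ has profile $\mathsf A$.

Likewise, a $\cZ$-valued gauge transformation $s$ takes $\hat z$ to $\exp(n_0\hat T_0+n_1\hat T_1)$. Both of these connections are trivial on edges which do not cross the horizontal axis, so $s$ is constant on each side of the axis. Put $\hat u:=s\exp(\Theta_0\hat T_0+\Theta_1\hat T_1)$. Then $\hat B^{\hat u}-I$ has profile $\hat{\mathsf A}$, which is defined like $\mathsf A$ with $\hat T_i$ in place of $T_i$.

Along an edge $e$ crossing a cut, $u$ jumps by the central factor $z_e^{-1}$ and $\hat u$ jumps by $\hat z_e^{-1}$. These factors agree by hypothesis. Therefore $v:=\hat u^{-1}u$ is smooth away from $\cR_0$, with $C^3$ norm $O(1)$ on $\Omega$. Let $\tilde v$ be given by Lemma \ref{lem:extend}, and set
\[
A^0:=B^u,\qquad A^1:=\hat B^{\hat u\tilde v}.
\]
Outside $\cR_{1/10}$ we have $\hat u\tilde v=u$. Hence $Z(\hat B)/Z(B)=Z(A^1)/Z(A^0)$, where both partition functions on the right have boundary spins $u^{-1}g$. Moreover, $A^1-I$ has profile $\mathsf A^1:=\tilde v^{-1}\hat{\mathsf A}\tilde v+\tilde v^{-1}d\tilde v$, which equals $u^{-1}du=\mathsf A$ outside $\cR_{1/10}$.

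The $\g$-valued field $a:=\log(A^1(A^0)^{-1})$ is supported in $\cR_{1/5}$ and has profile $\mathsf A^1-\mathsf A$. For $0\le t\le1$, let $A^t:=e^{ta}A^0$. Then $A^t-I$ has profile $(1-t)\mathsf A+t\mathsf A^1$. The derivative of $\log Z(A^t)$ is $\E J(a)$ in the background $A^t$. This is $O(\delta)$ by Proposition \ref{prop:current}, and integrating in $t$ finishes the proof.
\end{proof}

\section{Full model}\label{sec:full}

We return to lattice Yang--Mills on $\Z^d$. The goal of this section is the following statement.

\begin{theorem}[Area law for large loops]\label{thm:large}
Assume \eqref{eq:par1}--\eqref{eq:par2}. There is $C_*=C_*(d,N,\beta,\kappa,L)$ such that every rectangular loop $\ell$, with side lengths $R_1,R_2$, is contained in a finite edge set $\cE$ for which the following holds under all boundary conditions.
\begin{enumerate}
\item If $\ell$ does not lie in a sheet and $R_1,R_2\ge CL$, then $|\langle W_\ell\rangle_\cE|\le\exp(-cR_1R_2/L)$.
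\item If $\ell$ lies in a sheet and $R_1,R_2\ge C_*$, then $|\langle W_\ell\rangle_\cE|\le\exp(-R_1R_2/C_*)$.
\end{enumerate}
\end{theorem}

We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\bar\beta:=\max(\beta,1)$ and $L:=\lceil\exp(\bar\beta^2/\delta_0)\rceil$. Choose the constant in the definition of $\xi$ so that $\xi\ge\max(L^{20},CL,L/c)$, with $C,c$ as in Theorem \ref{thm:large}. Then \eqref{eq:par1}--\eqref{eq:par2} hold with $\bar\beta$ in place of $\beta$. Theorem \ref{thm:large} gives the required bounds on $\langle W_\ell\rangle_\cE$ when both sides are long. If the shorter side is at most $R_*:=\max(C_*,\xi)$, then the longer side is at least $\area(\ell)/R_*$, and we use Lemma \ref{lem:perimeter}. Averaging over boundary conditions proves the theorem for Gibbs measures.

Given a box $\Lambda$, set $\beta_p=0$ on the mixed and transverse plaquettes not contained in $\Lambda$. This preserves \eqref{eq:par2}. With these couplings, $\langle W_\ell\rangle_{\Lambda'}=\langle W_\ell\rangle_\Lambda$ for every box $\Lambda'\supseteq\Lambda$. Indeed, the longitudinal plaquettes outside $\Lambda$ can be removed one at a time, from the outside inward, by integrating over an edge which lies in no other remaining plaquette of nonzero coupling. Take $\Lambda'$ to contain all plaquettes meeting $\cE$, and condition on the edges outside $\cE$.
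\end{proof}

In Section \ref{sec:twisted}, we define twisted weights and show that they depend weakly on each non-longitudinal twist. In Section \ref{sec:reduction}, we bound Wilson loop expectations by a percolation probability. We estimate that probability in Section \ref{sec:perc}.

\subsection{Twisted weights}\label{sec:twisted}

Define the coarse-graining map $\Pi:\Z^2\times\Z^{d-2}\to\Z^d$ by $\Pi(x,y):=(\lfloor x/L\rfloor,y)$. Cells of the target lattice are called \emph{coarse}. The map $\Pi$ sends each edge or plaquette onto a coarse cell of the same dimension, or else collapses it.

Let $h$ be a $\cZ$-valued connection on the coarse lattice, and write $dh$ for its plaquette holonomies. We define $(hU)_e:=h(\Pi e)U_e$, with the convention that collapsed cells have value $1$. Then
\begin{equation}\label{eq:hU}
(hU)_p=dh(\Pi p)\,U_p,\qquad W_\ell(hU)=h(\Pi\ell)\,W_\ell(U),
\end{equation}
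where $h(\Pi\ell)$ is the holonomy of $h$ around the coarse loop $\Pi\ell$.

A \emph{twist} is any $\cZ$-valued function $\omega$ on coarse plaquettes. It need not be of the form $dh$. A \emph{link} is an edge $\st=(y,y')$ of $\Z^{d-2}$, positively oriented. For a positively oriented edge $e$ of $\Z^2$, the product $e\times\st$ is a mixed plaquette. The formula
\[
z^{\omega,\st}_e:=\omega(\Pi(e\times\st))
\]
defines a $\cZ$-valued connection on $\Z^2$. It is pulled back from the coarse lattice, so its holonomy is trivial around all plaquettes other than the $p_o$, $o\in\Z^2$.

\begin{definition}[Monopole charge]
Let $z^{\omega,\st}(p_o)$ be the counterclockwise holonomy around $p_o$. The \emph{monopole charge} of $\omega$ at $(o,\st)$ is
\begin{equation}\label{eq:monopole}
m_\omega(o,\st):=z^{\omega,\st}(p_o)\,\frac{\omega(\Pi(p_o\times\{y'\}))}{\omega(\Pi(p_o\times\{y\}))}\in\cZ.
\end{equation}
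\end{definition}

This is the product of $\omega$ over the oriented faces of a coarse cube, so it equals $1$ when $\omega=dh$. For each $m\in\cZ$, fix $T(m)\in\g$ with $e^{T(m)}=m$ and $|T(m)|\le2\pi$, taking $T(1)=0$.

\begin{definition}[Twisted weight]
Let $p=e\times\st$ be a mixed plaquette, with $e=(x,x')$ and $\st=(y,y')$. Suppose that $\alpha_o(e)\ne0$ for some $o$; recall \eqref{eq:alpha}. Let $k$ be the holonomy of $U$ along a fixed shortest path from $(Lo,y)$ to $(x,y)$, and set
\[
\Delta_p^\omega:=\exp\big(-\alpha_o(e)\,k^{-1}T(m_\omega(o,\st))\,k\big).
\]
For all other plaquettes, set $\Delta^\omega_p:=I$. Given a finite edge set $\cE$, define
\[
w_\omega(U):=\exp\Big(\sum_p\beta_p\ReTr\big(\omega(\Pi p)\,\Delta^\omega_p\,U_p\big)\Big),
\]
where the sum is over plaquettes with an edge in $\cE$.
\end{definition}

Thus $w_1$ is the Yang--Mills weight. The factors $\Delta^\omega_p$ are nontrivial only near monopoles, so \eqref{eq:hU} gives
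\begin{equation}\label{eq:exact}
w_{dh}(U)=w_1(hU).
\end{equation}
We always take $\cE$ to contain a large neighborhood of the coarse plaquettes under discussion.

Let $P$ be a mixed coarse plaquette. The plaquettes mapped onto $P$ are the $e\times\st$, where $\st=(y,y')$ is fixed and $\bar e$ crosses a fixed unit segment between two integer points. We translate and rotate the plane so that this segment is $\cR_0$, and use the notation of Section \ref{sec:planar}. Let $D_P$ be the set of transverse edges $\{x\}\times\st$ with $x\in V$. We call $P$ \emph{good} for $U$ if $\dist(U_p,\cZ)\le L^{-4}$ for every plaquette $p$ of the sheet $y$ inside $\cR_{3/4}$. If $P$ is a transverse coarse plaquette, we set $D_P=\varnothing$ and always call $P$ good. In both cases, let
\[
Z_P^\omega(U):=\int w_\omega(U)\prod_{e\in D_P}dU_e.
\]

\begin{prop}[Local insensitivity]\label{prop:local}
Suppose that the twists $\omega,\hat\omega$ differ only at a mixed or transverse coarse plaquette $P$, and that $P$ is good for $U$. Then
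\[
|\log Z_P^{\hat\omega}(U)-\log Z_P^\omega(U)|\le C_0\delta,
\]
where $C_0$ depends only on $d$ and $N$.
\end{prop}

\begin{proof}
If $P$ is transverse, then no monopole charge changes. Only $L^2$ terms of the action change, each by $O(L^{-3})$, and we are done.

Let $P$ be mixed. The transverse plaquettes meeting $D_P$ contribute $O(1/L)$ to the action, so we may drop them. Every other term which involves $D_P$, or which differs between $\omega$ and $\hat\omega$, comes from a plaquette $e\times\st$ with $e\in E$. Write $A_e$ and $A'_e$ for the edge variables in the sheets $y$ and $y'$, and $U_x$ for the variable on $\{x\}\times\st$. The term of $e=(x,x')$ is
\begin{equation}\label{eq:term}
\beta_{e\times\st}\ReTr\big(z_e^{\omega,\st}\Delta^\omega_{e\times\st}A_e\,U_{x'}(A_e')^{-1}U_x^{-1}\big).
\end{equation}

Let $u_x$ be the holonomy of $A$ from a fixed root to $x$, along a comb-shaped spanning tree of the sites in $\cR_{3/4}$. Then $u_xA_eu_{x'}^{-1}$ is a product of $O(L)$ conjugates of plaquette variables or their inverses. Since $P$ is good,
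\[
A_e=\lambda_eu_x^{-1}u_{x'}+O(L^{-3})\qquad\text{for some }\lambda_e\in\cZ.
\]
Consequently, in the dressing around $o_i$, we have
\[
k^{-1}T(m_\omega(o_i,\st))k=u_x^{-1}T_iu_x+O(L^{-2}),\qquad T_i:=u_{Lo_i}T(m_\omega(o_i,\st))u_{Lo_i}^{-1}.
\]
By \eqref{eq:monopole}, we can factor $z^{\omega,\st}=z'z$ inside $\cR_{3/4}$, where $z'$ depends only on the longitudinal part of $\omega$, and $z$ has holonomy $m_\omega(o_i,\st)=e^{T_i}$ around $p_{o_i}$ and is flat elsewhere. Let $B$ be the dressed twist with data $z,T_0,T_1$. Then
\[
z_e^{\omega,\st}\Delta^\omega_{e\times\st}A_e=\lambda_ez'_e\,u_x^{-1}B_eu_{x'}+O\big(L^{-3}+L^{-2}(|\alpha_{o_0}(e)|+|\alpha_{o_1}(e)|)\big).
\]
The errors change the action by $O(\beta/L)$ in total. The same formula holds for $\hat\omega$, with the same $\lambda,z',u$ and with another dressed twist $\hat B$. The pair $B,\hat B$ satisfies the hypothesis of Theorem \ref{thm:planar}.

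For $x\in V$, substitute $U_x=u_x^{-1}g_x\tilde U_x$, where $g_x$ and $\tilde U_x$ are independent Haar elements of $\SU(N)$ and $G$. For $x\notin V$, put $g_x=I$ and $\tilde U_x=u_xU_x$. Up to the errors above, \eqref{eq:term} becomes
\[
\ReTr(g_x^{-1}B_eg_{x'}S_e),\qquad S_e:=\beta_{e\times\st}\lambda_ez_e'\,\tilde U_{x'}(A'_e)^{-1}\tilde U_x^{-1}.
\]
We have $|S_e|\le\beta$. For each fixed $\tilde U$, Theorem \ref{thm:planar} shows that the integrals over $g$ for $B$ and $\hat B$ agree up to a factor $e^{O(\delta)}$. It remains to integrate over $\tilde U$.
\end{proof}

\subsection{Reduction to percolation}\label{sec:reduction}

The following model lives on the coarse lattice.

\begin{definition}[Percolation model]\label{def:perc}
Fix an integer $r_0\ge1$ and a rectangular loop $\ell'$. Suppose we are given a set of \emph{marked} sites and a set of \emph{light} sites. A site $v$ is a \emph{hole} if $v,v-\be_3,\dots,v-\be_d$ are all light. A plaquette is \emph{open} if at least one of the following holds:
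\begin{enumerate}
\item its base is within distance $r_0$ of a marked site or of $\ell'$;
\item it is longitudinal, and its base is not a hole.
\end{enumerate}
Given a box $\Gamma\supseteq\ell'$, we say that $\ell'$ is \emph{spanned in $\Gamma$} if there is a finite $2$-chain $\Sigma$ of open plaquettes, with coefficients in $\Z/N\Z$, such that $\partial\Sigma=\ell'$ on every edge of $\Gamma$. Under $\Prob_{\mathsf p,\mathsf q}$, each site is marked with probability $\mathsf p$ and light with probability $\mathsf q$, all independently.
\end{definition}

The spanning event is increasing in the marked set and decreasing in the light set.

\begin{prop}[Reduction to percolation]\label{prop:reduction}
There are $r_0=r_0(d)$, $\mathsf p\le C\delta$ and $\mathsf q=\mathsf q(d,N,\beta,\kappa,L)>0$ such that the following holds. For every rectangular loop $\ell$ with both sides at least $2L$, and every box $\Gamma\supseteq\Pi\ell$, there is a finite edge set $\cE\supseteq\ell$ such that, under all boundary conditions,
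\[
|\langle W_\ell\rangle_\cE|\le\Prob_{\mathsf p,\mathsf q}(\Pi\ell\text{ is spanned in }\Gamma).
\]
\end{prop}

\begin{proof}
Let $\cE$ consist of all edges whose image under $\Pi$ is within distance $10L^4$ of $\Gamma$. Let $\mathcal G$ be the finite group of $\cZ$-valued connections on the edges of $\Gamma$, extended by $1$. Let $\mathcal P$ be the set of coarse plaquettes with an edge in $\Gamma$. For $h\in\mathcal G$, the twist $dh$ is trivial outside $\mathcal P$.

\smallskip
\emph{Step 1: Introducing the twists one at a time.} Color the non-longitudinal plaquettes of $\mathcal P$ by their directions and by their base modulo $10$. List them as $P_1,\dots,P_n$, one color after another. Let $\omega$ be a twist which is trivial outside $\mathcal P$. Let $\omega_i$ agree with $\omega$ on all longitudinal plaquettes and on $P_1,\dots,P_i$, and equal $1$ elsewhere.

Starting from a configuration $U^0$, we define $U^1,\dots,U^n$ recursively. To obtain $U^i$ from $U^{i-1}$, resample the edges of $D_{P_i}$ from their conditional law under $w_{\omega_i}$. This law depends only on $\omega$ and $U^{i-1}$ within coarse distance $3$ of $P_i$. We realize the new values as a measurable function of these local data and of an independent uniform variable $\eta_i\in[0,1]$. Set
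\[
\Psi_i:=\log Z_{P_i}^{\omega_i}(U^{i-1})-\log Z_{P_i}^{\omega_{i-1}}(U^{i-1}),
\]
which depends on the same local data. Neither $U^i$ nor $\Psi_i$ depends on the values of $U^{i-1}$ on $D_{P_i}$. Integrating these values first, we find for every bounded $F$ that
\[
\iint F(U^i)e^{\Psi_i}w_{\omega_{i-1}}(U^{i-1})\,dU^{i-1}d\eta_i=\int F(U)w_{\omega_i}(U)\,dU.
\]
By iteration,
\begin{equation}\label{eq:circuit}
\iint F(U^n)\exp\Big(\sum_i\Psi_i\Big)w_{\omega_0}(U^0)\,dU^0d\eta=\int F(U)w_\omega(U)\,dU.
\end{equation}

Steps of the same color do not affect one another, and the number of colors depends only on $d$. Hence there is $r_1=r_1(d)$ with the following property. For fixed $(U^0,\eta)$, the quantity $\Psi_i$ depends on $\omega$ only through plaquettes based within distance $r_1$ of the base of $P_i$. Similarly, $W_\ell(U^n)$ depends on $\omega$ only through plaquettes based within distance $r_1$ of $\Pi\ell$. We take $r_0:=r_1+3$.

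Longitudinal edges are never resampled, so $U^0$ determines which $P_i$ are good. By Proposition \ref{prop:local}, $|\Psi_i|\le C_0\delta$ whenever $P_i$ is good.

The initial weight can be written as
\begin{equation}\label{eq:initial}
w_{\omega_0}(U^0)=w_1(U^0)\exp\Big(\sum_{v\in\Z^d}\Phi_v\Big).
\end{equation}
Here, if $v$ is the base of $\Pi(p_o\times\{y\})$, then $\Phi_v$ collects the change in the term of $p_o\times\{y\}$ and the changes caused by the dressings at $(o,\st)$, for links $\st$ starting at $y$. By \eqref{eq:monopole}, $\Phi_v$ depends on $\omega$ only through the longitudinal plaquettes based at $v,v+\be_3,\dots,v+\be_d$. It vanishes far from $\Gamma$, and $|\Phi_v|\le K:=C(\kappa+\beta L^2)$.

\smallskip
\emph{Step 2: Averaging over center fields.} Take $\omega=dh$. Consider the probability measure on triples $(h,U^0,\eta)$, with $h\in\mathcal G$, whose density is proportional to
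\[
w_1(U^0)\exp\Big(\sum_v\Phi_v+\sum_i\Psi_i\Big).
\]
By \eqref{eq:exact}, \eqref{eq:circuit}, \eqref{eq:initial} and Haar invariance, $hU^n$ has the Yang--Mills law on $\cE$. In particular,
\begin{equation}\label{eq:representation}
\langle W_\ell\rangle_\cE=\E\big[h(\Pi\ell)\,W_\ell(U^n)\big].
\end{equation}

Given the triple, we assign statuses independently as follows. A good $P_i$ is \emph{inactive} with probability $e^{-C_0\delta-\Psi_i}$, and is \emph{active} otherwise. A $P_i$ which is not good is always active. A site $v$ is light with probability $e^{-K-\Phi_v}$. We mark the bases of the good active plaquettes. For each rough tile of $U^0$, consider the $L^8$ coarse sites onto which $\Pi$ maps its bases. We mark all of them if one of them is within distance $5$ of $\Gamma$. In this way, the base of every active plaquette is within distance $3$ of a marked site.

Condition on $U^0$, $\eta$ and all statuses. The conditional law of $h$ is proportional to
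\[
\prod_{P_i\text{ good, active}}\big(e^{\Psi_i}-e^{-C_0\delta}\big)\prod_{P_i\text{ not good}}e^{\Psi_i}\prod_{v\text{ not light}}\big(e^{\Phi_v}-e^{-K}\big).
\]
Let $\mathcal O$ be the set of open plaquettes in $\mathcal P$, with $\ell'=\Pi\ell$. By Step 1, both this density and $W_\ell(U^n)$ are functions of $dh|_{\mathcal O}$.

Suppose that some $h'\in\mathcal G$ satisfies $dh'|_{\mathcal O}=1$ and $h'(\Pi\ell)\ne1$. The substitution $h\mapsto hh'$ then shows that the conditional expectation of $h(\Pi\ell)W_\ell(U^n)$ is zero. If there is no such $h'$, then the character $h\mapsto h(\Pi\ell)$ factors through the homomorphism $h\mapsto dh|_{\mathcal O}$. A character of a subgroup of $\cZ^{\mathcal O}$ extends to the whole group. So there is $\Sigma:\mathcal O\to\Z/N\Z$ with
\[
h(\Pi\ell)=\prod_{P\in\mathcal O}dh(P)^{\Sigma(P)}\qquad\text{for all }h\in\mathcal G.
\]
This says that $\partial\Sigma=\Pi\ell$ on every edge of $\Gamma$. Since $|W_\ell|\le1$, we conclude from \eqref{eq:representation} that $|\langle W_\ell\rangle_\cE|$ is at most the probability that $\Pi\ell$ is spanned in $\Gamma$.

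\smallskip
\emph{Step 3: Comparison with independent fields.} The configurations $U^0$ and $hU^n$ have the same rough tiles. The interior edges of one tile do not affect the roughness of another. By Lemma \ref{lem:rough}, the rough tiles which produce marks are thus dominated by an independent family of density $\exp(-L^{11})$. Distinct tiles correspond to disjoint sets of $L^8$ coarse sites, so these marks are dominated by independent marks of density $\exp(-L^3)$.

Given any triple, each good plaquette is active with probability at most $2C_0\delta$, and each site is light with probability at least $\mathsf q:=e^{-2K}$, independently. We may therefore couple our sets with a sample of $\Prob_{\mathsf p,\mathsf q}$, for $\mathsf p:=d^2C_0\delta+\exp(-L^3)$, which has more marked sites and fewer light sites. The proposition follows by monotonicity.
\end{proof}

\subsection{Percolation estimate}\label{sec:perc}

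In this subsection, constants depend only on $d$ and $r_0$. It is important that the threshold for $\mathsf p$ does not depend on $\mathsf q$, which may be extremely small.

\begin{prop}\label{prop:perc}
There is $\mathsf p_0=\mathsf p_0(d,r_0)>0$ such that the following holds for $\mathsf p\le\mathsf p_0$ and $\mathsf q>0$. Let $\ell'$ be a rectangular loop with side lengths $R_1,R_2$, and let the box $\Gamma$ contain a sufficiently large neighborhood of $\ell'$.
\begin{enumerate}
\item If $\ell'$ does not lie in a sheet and $R_1,R_2\ge C$, then it is spanned in $\Gamma$ with probability at most $\exp(-cR_1R_2)$.
\item There is $n=n(d,r_0,\mathsf q)$ such that if $\ell'$ lies in a sheet and $R_1,R_2\ge Cn$, then it is spanned in $\Gamma$ with probability at most $\exp(-R_1R_2/n^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a site \emph{occupied} if it is within distance $r_0+2$ of a marked site. We use the standard fact that a graph of bounded degree has at most $C^m$ connected sets of size $m$ containing a given vertex.

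\smallskip
\emph{Proof of (1).} Let the sides of length $R_2$ point in a transverse direction $j$. Consider a hyperplane $\{v_j=t\}$ which meets these sides, at sites $u,u'$ say, and which is at distance more than $r_0+1$ from the other two sides. The plaquettes which are based in this hyperplane and contain direction $j$ correspond to edges of the hyperplane. None of them is longitudinal.

A spanning chain $\Sigma$ restricts to a finite $1$-chain on these edges, whose boundary inside $\Gamma$ is $\pm(u-u')$. The boundary coefficients of each connected component of a finite $1$-chain sum to zero. So the component of $u$ contains $u'$ or leaves $\Gamma$. In either case it contains a self-avoiding path from $u$ to distance $R_1$. Take the first $m:=R_1-2r_0-5$ sites after the last visit of this path to the ball of radius $r_0+2$ around $u$. They are at distance more than $r_0+2$ from both $u$ and $u'$. Since the corresponding plaquettes are open, these sites are all occupied.

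Any $m$ sites include $cm$ whose occupation events are independent. Hence such a path exists with probability at most $C(2d)^m(C\mathsf p)^{cm}$. This is at most $e^{-R_1/2}$ if $\mathsf p_0$ is small and $R_1\ge C$. The existence of such occupied paths is independent over hyperplanes spaced $2r_0+5$ apart. There are at least $cR_2$ such hyperplanes, which proves (1).

\smallskip
\emph{Proof of (2).} Let $n\ge r_0+3$ be an integer, to be chosen below. Call a site \emph{clear} if it is joined to a hole by a nearest-neighbor path of unoccupied sites in its own sheet, with at most $n$ steps. We first observe that
\begin{equation}\label{eq:clear}
\begin{gathered}
\text{if $v$ is clear and $\dist(v,\ell'\cup\Gamma^c)>2n$, then every spanning}\\
\text{chain $\Sigma$ vanishes on all plaquettes based at $v$.}
\end{gathered}
\end{equation}
Indeed, no non-longitudinal plaquette based within distance one of the path is open. The equation $\partial\Sigma=0$ therefore forces $\Sigma$ to be constant on the longitudinal plaquettes based along the path. The one based at the hole is not open, so the constant is zero.

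Partition $\Z^d$ into cubes of side $n$. Call a cube \emph{crossed} if a $*$-path of non-clear sites runs from the cube to distance $n$ from it. This event depends only on sites within distance $3n$ of the cube. Let $\pi_n$ be its probability. We claim that, for small $\mathsf p_0$,
\begin{equation}\label{eq:crossed}
\pi_n\le Cn^d\big((1-\mathsf q^{d-1})^n+e^{-cn}\big).
\end{equation}

Within one sheet, sites are holes independently, each with probability $\mathsf q^{d-1}$. Given the marks, a site in an infinite unoccupied component of its sheet thus fails to be clear with probability at most $(1-\mathsf q^{d-1})^n$. This accounts for the first term in \eqref{eq:crossed}. It remains to consider paths all of whose sites are occupied or lie in finite unoccupied components of their sheets.

Divide the marked sites into \emph{clusters} by joining those within distance $r_2:=2r_0+5$. For small $\mathsf p_0$, all clusters are almost surely finite. Choose a root in each cluster $\cC$, and let $B(\cC)$ be the ball of radius $r_2|\cC|$ around the root. By planar duality, a finite unoccupied component of a sheet is surrounded by a $*$-circuit of occupied sites. This circuit lies within distance $r_0+2$ of a single cluster. So every site of our path lies in some $B(\cC)$.

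It follows that there are distinct clusters $\cC_1,\dots,\cC_k$ such that $B(\cC_1)$ meets the cube, consecutive balls are within distance one, and $m:=\sum_i|\cC_i|\ge cn$. For given $m$, there are at most $2^m$ choices of the sizes $m_i=|\cC_i|$. There are at most $C(n+m_1)^d$ choices for the first root, and $C(m_i+m_{i+1})^d$ for each subsequent root. Given the roots, there are at most $C^m$ choices for the sets. These sets are disjoint, so they are all marked with probability $\mathsf p^m$. The total probability is at most $Cn^d\sum_{m\ge cn}(C\mathsf p)^m$. This proves \eqref{eq:crossed}, with $\mathsf p_0$ independent of $\mathsf q$.

Now suppose that $\Sigma$ spans $\ell'$. Let $S$ consist of the sites of $\ell'$ and the bases of the plaquettes on which $\Sigma\ne0$. Let $S_0$ be the $*$-component of $S$ containing $\ell'$. Plaquettes which share an edge have bases within distance one. Hence the restriction $\Sigma_0$ of $\Sigma$ to plaquettes based in $S_0$ still spans $\ell'$.

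We claim that $S_0$ meets at least $m_*:=\lceil R_1R_2/n^2\rceil$ cubes. If $S_0$ comes within distance $2$ of $\Gamma^c$, this holds because $\Gamma$ is large. Otherwise, $\partial\Sigma_0=\ell'$ on all of $\Z^d$. Projecting onto the first two coordinates gives a finite planar $2$-chain whose boundary is the rectangle. Such a chain is nonzero on all $R_1R_2$ enclosed plaquettes. So the projection of $S_0$ has at least $R_1R_2$ points, and the claim follows.

We may therefore choose a $*$-connected family of exactly $m_*$ cubes which meet $S_0$ and include a fixed cube meeting $\ell'$. As $\Gamma$ is large, they are all at distance more than $3n$ from $\Gamma^c$. At most $C(R_1+R_2)/n$ of them are within distance $3n$ of $\ell'$, and this is at most $m_*/2$ when $R_1,R_2\ge Cn$. The others are crossed, by \eqref{eq:clear} and the connectedness of $S_0$. Among these, we can select $cm_*$ cubes whose crossing events are independent. The spanning probability is thus at most $C^{m_*}\pi_n^{cm_*}$. By \eqref{eq:crossed}, we can fix $n=n(d,r_0,\mathsf q)$ so that this is at most $e^{-m_*}$.
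\end{proof}

We can now finish the argument.

\begin{proof}[Proof of Theorem \ref{thm:large}]
Choose $\delta_0$ small enough that the density $\mathsf p$ in Proposition \ref{prop:reduction} is at most $\mathsf p_0(d,r_0)$. The map $\Pi$ preserves the length of a transverse side of $\ell$. It sends a longitudinal side of length $R\ge2L$ to one of length at least $R/(2L)$. Thus $\area(\Pi\ell)\ge\area(\ell)/(2L)$ if $\ell$ does not lie in a sheet, and $\area(\Pi\ell)\ge\area(\ell)/(4L^2)$ if it does. Take $\Gamma$ large enough for Proposition \ref{prop:perc} to apply to $\Pi\ell$, and take $\cE$ from Proposition \ref{prop:reduction}. The two parts of Proposition \ref{prop:perc} give the two parts of the theorem, with $C_*=C(nL)^2$.
\end{proof}

\end{document}
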